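\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\T{\mathbf{T}}
\def\Co{\mathcal{C}}
\def\Q{\mathcal{Q}}
\def\supp{\mathop{\mathrm{supp}}}
\def\re{\mathop{\mathrm{Re}}}
\def\qed{\hbox{\ Q.E.D.}\vspace{.3cm}}

\title{Hopf rigidity for time-periodic natural systems on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We classify the time-periodic natural systems without conjugate points on the
torus of dimension $n\geq 2$. The metric, the magnetic field and the electric
field are arbitrary, and all three may depend on time. Either the system becomes
translation invariant and free of magnetic field in a moving frame, or the orbits
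with conjugate points fill a volume at least $cR^{n-1}$ among those of speed at
most $R$, for all large $R$. The exponent is optimal. In particular, such a system
cannot be totally integrable near infinity without being so everywhere.
\end{abstract}

\section{Introduction}

Let $\T^n=\R^n/\Z^n$, and consider a C$^\infty$ Lagrangian
$$L(t,x,v)=\tfrac12\,g_t(v,v)+A(t,x)\cdot v-V(t,x),\qquad (t,x)\in\R\times\R^n,$$
where $g_t$ is a family of Riemannian metrics. Its electric and magnetic fields are
$$E=-\partial_tA-\nabla V,\qquad B_{ij}=\partial_iA_j-\partial_jA_i .$$
We call $L$ a {\sl natural system} on $\T^n$ if $g$, $E$ and $B$ are periodic,
which will always mean $\Z^{n+1}$-periodic in $(t,x)$. The potentials $A$ and $V$
need not be periodic, so that non exact fields are allowed. We are interested in
the following problem: which natural systems have no conjugate points?

For a fixed metric and no fields, the answer is that the metric must be flat. This
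was proved by Hopf \cite{H} for $n=2$ and by Burago and Ivanov \cite{BI} for all
$n$. For autonomous Tonelli Hamiltonians on $T^*\T^n$, the absence of conjugate
points is equivalent to total integrability, that is, to the existence of a
continuous foliation by invariant Lagrangian graphs \cite{AABZ}. The search for new
totally integrable systems is the subject of Bialy's part of the problem list
\cite{OP}.

In \cite{BP}, Bialy and Polterovich treated the Euclidean metric with $A=0$ and a
periodic potential $V(t,x)$, and found that $V$ cannot depend on $x$. In \cite{B2},
Bialy reached the same conclusion for $n\geq3$ assuming only that the orbits near
infinity are minimizing. He observed that this fails for $n=1$, and left open the
case $n=2$.

Magnetic fields were studied in \cite{B1}, for autonomous systems with a
conformally flat metric: a non zero field creates conjugate points on each energy
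level. See also \cite{AMT} for an integral curvature inequality on general
manifolds.

In all these results the kinetic energy does not depend on time. When it does, the
energy of a fast orbit may change by a definite factor in one period, and there are
new examples. We say that a natural system is {\sl uniform} if $g_t$ is given by a
matrix $G(t)$ independent of $x$, if $B=0$, and if $E$ is independent of $x$. Its
equation is
$$\frac{d}{dt}\bigl(G(t)\dot x\bigr)=E(t),$$
and it has no conjugate points. Further examples are obtained by the substitution
$x=\varphi_t(y)$, where $\varphi_t$ is a smooth $1$-periodic family of
diffeomorphisms of $\T^n$. We call such a family a {\sl moving frame}.

We will see that there are no other examples, and that every other system has many
fast orbits with conjugate points. Given $r>0$, let
$\Co_r\subset\R\times\T^n\times\R^n$ be the set of all points
$(t,\gamma(t),\dot\gamma(t))$, $t\in[a,b]$, where $\gamma:[a,b]\to\T^n$ is an
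extremal which has conjugate points and satisfies $|\dot\gamma|>r$ on $[a,b]$. Here
$|\cdot|$ is the Euclidean norm. Let $N_r(R)$ be the Lebesgue measure of the part
of $\Co_r$ where $0\leq t\leq1$ and $|v|\leq R$. Our main result is:

\begin{theorem}\label{main}
Let $L$ be a natural system on $\T^n$, with $n\geq2$. Then either $L$ is uniform in
some moving frame, or
\begin{equation}\label{growth}
\liminf_{R\to\infty}\ \frac{N_r(R)}{R^{n-1}}>0\qquad\textrm{for every } r>0 .
\end{equation}
\end{theorem}

Thus $L$ is uniform in a moving frame as soon as its sufficiently fast extremals
have no conjugate points. The same holds if the orbits with conjugate points fill a
finite volume. This contains the theorem of \cite{B2}, together with its
two-dimensional case. The exponent $n-1$ is attained by a pendulum together with
free rotators, as we shall compute in section \ref{pendulum}. Since the theorem
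concerns high speeds, it does not settle the conjecture of \cite{B1} about a single
energy level for an arbitrary metric.

The proof uses the theorem of Burago and Ivanov, and the method of integrating the
linearized equation over the phase space, which comes from \cite{H}, \cite{G} and,
with a cut-off in the momenta, from \cite{BP}, \cite{B2}. What we add are test
fields adapted to the resonances of a time-dependent metric. Their contribution to
the second variation is of larger order than the cost of the cut-off.

Suppose now that $A$ and $V$ are periodic, and let
$H=\frac12\Vert p-A\Vert_{g_t}^2+V$ be the Hamiltonian. By a {\sl classical
solution} we mean a C$^1$ function $u:\R\times\R^n\to\R$ with periodic differential
such that
$$\partial_tu+H(t,x,d_xu)=0 .$$
The graph of $d_xu$ is then an invariant torus in $\T^1\times T^*\T^n$. In section
\ref{means} we will deduce:

\begin{corollary}\label{graphs}
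Let $n\geq2$. Either $\T^1\times T^*\T^n$ is smoothly foliated by graphs of
classical solutions, or there are $c>0$ and an open set, disjoint from the graphs
of all classical solutions, whose part in $\{|p|\leq R\}$ has volume at least
$cR^{n-1}$ for all large $R$.
\end{corollary}

\section{Conjugate points and the second variation.}\label{prelim}

We collect here the classical facts that will be needed, and we fix the notation.
Extremals of a natural system are defined for all time, since their kinetic energy
grows at most exponentially. Vector fields along them will be regarded as functions
with values in $\R^n$.

An extremal $\gamma:[a,b]\to\T^n$ {\sl has conjugate points} if some non zero
Jacobi field along it vanishes at two different times in $[a,b]$. We denote by
$Q_\gamma$ the second variation of the action, on fields which vanish at the ends.

\begin{proposition}\label{jacobi}
(Jacobi; see \cite{Ha}, Ch.~XI.) If $\gamma:[a,b]\to\T^n$ has no conjugate points,
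then $Q_\gamma\geq0$. If it has conjugate points, then the second variation of its
extension to any interval $[a',b']$ with $a'<a$ and $b<b'$ takes a negative value.
\end{proposition}

A negative value of the second variation persists under small changes of the
extremal. Therefore $\Co_r$ is open. It is also invariant under $t\mapsto t+1$.

The substitution $x=\varphi_t(y)$ replaces $g_t$ by $\varphi_t^*g_t$, and replaces
the form $A\cdot dx-V\,dt$ by its pull-back plus a periodic $1$-form. So a natural
system remains natural in any moving frame. Extremals and conjugate points are
preserved. The induced map $(t,x,v)\mapsto(t,y,w)$ has a Jacobian bounded above and
below, and the same is true of the ratio $(1+|w|)/(1+|v|)$. It follows that
property (\ref{growth}) does not depend on the frame.

Assume for the rest of this section that $g_t$ is given by a matrix $G(t)$
independent of $x$. We write $K=G^{-1}$, and we use the kinetic momentum $p=G(t)v$
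as a coordinate in place of $v$. This changes volumes and norms by bounded factors.
The equations of motion are
$$\dot x=Kp,\qquad \dot p=f(t,x,p):=E+BKp .$$
They preserve the measure $dx\,dp$, because $B$ is antisymmetric and so $BK$ has
zero trace. On $Z=\R\times\T^n\times\R^n$, the derivative along the orbits is
$$D=\partial_t+Kp\cdot\partial_x+f\cdot\partial_p .$$
Let $W=\partial f/\partial x$. This matrix has zero mean in $x$ for each $(t,p)$.
The Jacobi equation is $\frac{d}{dt}(G\dot\xi)=B\dot\xi+W\xi$, and
$$Q_\gamma(\xi)=\int\bigl(G\dot\xi\cdot\dot\xi+\xi\cdot B\dot\xi+\xi\cdot W\xi\bigr)\,dt .$$
For a uniform system, $G\dot\xi$ is a constant $\eta$ and
$\xi(b)-\xi(a)=(\int_a^bK\,dt)\,\eta$. This explains why there are no conjugate
points in that case.

Finally, for a smooth map $\xi:Z\to\R^n$ with compact support, we define the
{\sl mean second variation}
$$\Q(\xi)=\int_Z\bigl(G\,D\xi\cdot D\xi+\xi\cdot B\,D\xi+\xi\cdot W\xi\bigr)\,dt\,dx\,dp .$$

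\section{Proof of Theorem \ref{main}.}

If some metric $g_t$ is not flat, then (\ref{growth}) holds by lemma \ref{nonflat}.
Otherwise, by lemma \ref{frame}, we can pass to a moving frame in which $g_t$ is a
matrix $G(t)$. We suppose that the system is not uniform in this frame, we fix
$r>0$, and we prove (\ref{growth}).

By lemma \ref{mean}, if the support of $\xi$ lies in the region $|v|>r$, then
\begin{equation}\label{basic}
-\Q(\xi)\leq C\int_{\Co_r}(1+\Vert W\Vert)\,|\xi|^2 .
\end{equation}
We shall therefore look for bounded fields $\xi$, supported where $|p|$ is
comparable to $R$, for which $\Q(\xi)$ is very negative. The condition on the
support is then satisfied for large $R$. The letters $C$ and $\delta$ will denote
positive constants independent of $R$.

In two of the three cases below we take $\xi=ue$, where $e\in\R^n$ is a constant
vector and $u$ is a function. Since $e\cdot Be=0$, we have $\Q(ue)=q(u,u)$, where
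$$q(u_1,u_2)=\int_Z\bigl((Ge\cdot e)\,Du_1\,Du_2+w\,u_1u_2\bigr),
\qquad w=e\cdot We .$$
The term containing $w$ vanishes when $u_1$ and $u_2$ do not depend on $x$. Once
$k\in\Z^n\setminus\{0\}$ is chosen, a hat denotes the $k$-th Fourier coefficient in
$x$. Thus
\begin{equation}\label{what}
\hat w(t,p)=\int_{\T^n}w\,\exp(-2\pi i\,k\cdot x)\,dx
=2\pi i\,(k\cdot e)\ e\cdot\bigl(\hat E(t)+\hat B(t)K(t)p\bigr).
\end{equation}

We also fix three non negative smooth functions with compact support. The function
$\rho$ is supported in $(-1,2)$ and equals $1$ on $[0,1]$. The functions $\sigma_0$
and $\sigma$ are supported in $\R^n\setminus\{0\}$; the first is positive on the
unit sphere, and the second equals $1$ near $\supp\sigma_0$.

\medskip
{\sl First case: $B$ depends on $x$.}
Choose $k\neq0$ and $t_0\in(0,1)$ with $\hat B(t_0)\neq0$. A non zero antisymmetric
matrix has rank at least two. Hence there is a real vector $v_0$ with
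$k\cdot v_0=0$ and $\hat B(t_0)v_0\neq0$. We normalize it so that $p_0=G(t_0)v_0$
has norm one, and we choose $e$ with
$$(k\cdot e)\,\bigl(e\cdot\hat B(t_0)v_0\bigr)\neq0 .$$
Take non negative functions $\rho_0\in C_c^\infty(0,1)$ and
$\beta\in C_c^\infty(\R)$, with $\rho_0(t_0)>0$ and $\beta=1$ on $[-1,1]$. Define
\begin{eqnarray*}
\chi&=&\rho(t)\,\sigma(p/R),\\
\psi&=&\frac1R\,\rho_0(t)\,\sigma_0(p/R)\,
\beta\Bigl(\frac{k\cdot K(t)p}{\sqrt R}\Bigr)\,
\re\bigl(\hat w(t,p)\exp(2\pi i\,k\cdot x)\bigr).
\end{eqnarray*}
On the support of $\chi$ we have $f=O(R)$ and $W=O(R)$. So $D\chi=O(1)$, and
$$q(\chi,\chi)\leq CR^n .$$

The support of $\psi$ has measure $O(R^{n-1/2})$. On it,
$D(k\cdot x)=k\cdot Kp=O(\sqrt R)$, while $D(k\cdot Kp)$, $\hat w$ and $D\hat w$
are $O(R)$. Therefore $\psi=O(1)$ and $D\psi=O(\sqrt R)$, which gives
$$q(\psi,\psi)\leq CR^{n+1/2} .$$

Since $\chi=1$ near the support of $\psi$, the mixed term is
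$$q(\chi,\psi)=\int_Zw\,\psi
=\frac1R\int\rho_0(t)\,\sigma_0(p/R)\,
\beta\Bigl(\frac{k\cdot Kp}{\sqrt R}\Bigr)\,|\hat w|^2\,dt\,dp .$$
By (\ref{what}) there are an interval $I$ around $t_0$ and a ball $U$ centered at
$p_0$ such that $\rho_0\sigma_0|\hat w|^2\geq\delta R^2$ when $t\in I$, $p/R\in U$
and $R$ is large. Shrinking $I$, we may assume that for $t\in I$ the hyperplane
$k\cdot K(t)p=0$ meets the concentric ball of half the radius. The set of $p\in RU$
with $|k\cdot K(t)p|\leq\sqrt R$ then has measure at least $\delta R^{n-1/2}$.
Consequently
$$q(\chi,\psi)\geq\delta R^{n+1/2} .$$

Let $u=\chi-\lambda\psi$, with $\lambda>0$ small and independent of $R$. This
function is bounded independently of $R$, and the three estimates show that
$q(u,u)\leq-\delta R^{n+1/2}$ for large $R$. By (\ref{basic}), the measure of
$\Co_r\cap\supp\chi$ is at least $\delta R^{n-1/2}$. The support of $\chi$ covers
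at most three periods in time, so (\ref{growth}) follows.

\medskip
{\sl Second case: $B$ does not depend on $x$, and is not identically zero.}
Taking the mean in $x$ of the identity
$\partial_tB_{ij}=\partial_jE_i-\partial_iE_j$, we see that $B$ is constant. The
matrix $W=\partial E/\partial x$ is now bounded.

Choose vectors $e_1,e_2$ with $e_1\cdot Be_2=1$ and a non zero function
$\phi\in C_c^\infty(\R)$. The curve $\zeta_0=\phi\,e_1+\dot\phi\,e_2$ satisfies
$$\int\zeta_0\cdot B\dot\zeta_0\,dt=-2\int\dot\phi^2\,dt<0 .$$
This integral is the same for $\zeta(t)=\zeta_0(t/T)$, whereas
$\int G\dot\zeta\cdot\dot\zeta\,dt=O(1/T)$. We fix $T$ so large that
$$\kappa:=\int\bigl(G\dot\zeta\cdot\dot\zeta+\zeta\cdot B\dot\zeta\bigr)\,dt<0 .$$
Let $P(t)$ be the solution of $\dot P=BKP$ with $P(0)=\mathrm{Id}$. Its determinant
is one. Put
$$\xi=s\,\zeta(t),\qquad s=\sigma\bigl(P(t)^{-1}p/R\bigr).$$
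We have $D(P^{-1}p)=P^{-1}E$, so $Ds=O(1/R)$ for $t$ in the support of $\zeta$. As
$\xi$ does not depend on $x$, the term $\xi\cdot W\xi$ has zero integral. Hence
$$\Q(\xi)=\kappa\,R^n\int\sigma^2+O(R^{n-1}).$$
By (\ref{basic}), the measure of $\Co_r\cap\supp\xi$ is at least $\delta R^n$. The
number of periods involved does not depend on $R$, and (\ref{growth}) follows
again.

\medskip
{\sl Third case: $B=0$, and $E$ depends on $x$.}
Now $f=E$ and $W$ are bounded, and $\hat w$ depends only on $t$. By (\ref{what}) we
can choose $k\neq0$, a vector $e$ and a real function
$\rho_0\in C_c^\infty(0,1)$ such that $\rho_0\hat w$ is not identically zero. Let
$X(t)=\int_0^tK$. In the absence of force, $x-X(t)p$ would be constant along the
orbits. We define
\begin{eqnarray*}
m(p)&=&\int\rho_0(t)\,\hat w(t)\,\exp\bigl(2\pi i\,k\cdot X(t)p\bigr)\,dt,\\
\psi_0&=&\rho_0(t)\,\sigma_0(p/R)\,
\re\Bigl(m(p)\exp\bigl(2\pi i\,k\cdot(x-X(t)p)\bigr)\Bigr).
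\end{eqnarray*}
Integrating first in $x$ and then in $t$, we obtain
$$\int_Zw\,\psi_0=\int\sigma_0(p/R)\,|m(p)|^2\,dp .$$
Moreover $D(x-Xp)=-XE$ is bounded for $0\leq t\leq1$, and so
$$\psi_0^2+(D\psi_0)^2\leq C\,\sigma(p/R)\bigl(|m|^2+|\nabla m|^2\bigr).$$

The function $m$ and its partial derivatives are Fourier transforms of smooth
densities on the arc $\Gamma(t)=X(t)k$, $0\leq t\leq1$. Since
$k\cdot\dot\Gamma=Kk\cdot k>0$, lemma \ref{arc} applies to them. For $n\geq2$ the
integral of $\sigma_0$ over any hyperplane through the origin is positive. Thus,
for large $R$,
\begin{equation}\label{oneperiod}
\int_Zw\,\psi_0\geq\delta R^{n-1},\qquad q(\psi_0,\psi_0)\leq CR^{n-1}.
\end{equation}

We now repeat this function over many periods. Let $N$ be the integer part of $R$,
and
$$\chi=\rho(t/N)\,\sigma(p/R),\qquad\psi=\sum_{j=0}^{N-1}\psi_0(t-j,x,p).$$
As $f$ is bounded, $D\chi=O(1/R)$, and the support of $\chi$ has measure
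$O(R^{n+1})$. The terms of $\psi$ have disjoint supports, near which $\chi=1$. By
periodicity and (\ref{oneperiod}),
$$q(\chi,\chi)\leq CR^{n-1},\qquad q(\chi,\psi)\geq\delta R^n,\qquad
q(\psi,\psi)\leq CR^n .$$
For a small fixed $\lambda>0$, the function $u=\chi-\lambda\psi$ is bounded
independently of $R$ and satisfies $q(u,u)\leq-\delta R^n$ for large $R$. By
(\ref{basic}), the measure of $\Co_r\cap\supp\chi$ is at least $\delta R^n$. This
support covers at most $3N$ periods. Dividing by $3N$ we obtain (\ref{growth}).

\medskip
If none of the three cases occurs, the system is uniform. This completes the proof.
\qed

\section{Flat frames}

It remains to justify the reduction to a metric independent of $x$, and the two
lemmas on integrals. We begin with the reduction. It rests on the theorem of Burago
and Ivanov \cite{BI}: {\sl a Riemannian metric without conjugate points on $\T^n$
is flat}. This theorem becomes available because, during a short time, a fast
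extremal is close to a geodesic of the frozen metric.

\begin{lemma}\label{nonflat}
If $g_{t_0}$ is not flat for some $t_0$, then $\liminf_{R\to\infty}N_r(R)/R^n>0$
for every $r>0$.
\end{lemma}

{\sl Proof.} For $\epsilon>0$, the curve $\gamma(t)=c((t-\tau)/\epsilon)$ is an
extremal of $L$ if and only if $c$ is an extremal of
$$L_{\tau,\epsilon}(s,x,v)=\tfrac12\,g_{\tau+\epsilon s}(v,v)
+\epsilon A(\tau+\epsilon s,x)\cdot v-\epsilon^2V(\tau+\epsilon s,x).$$
The two second variations differ by a positive factor. This family of Lagrangians
is smooth up to $\epsilon=0$, where it gives the geodesics of $g_\tau$.

The metric $g_{t_0}$ has conjugate points. So there are a geodesic
$c_0:[0,S]\to\R^n$, with initial condition $(x_0,v_0)$, $v_0\neq0$, and a field
$\xi$ vanishing at the ends, on which the second variation is negative. By
continuity there is a bounded neighbourhood $U$ of $(t_0,x_0,v_0)$ with the
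following property. For $(\tau,x,v)\in U$ and $\epsilon$ small, the extremal of
$L_{\tau,\epsilon}$ on $[0,S]$ with initial condition $(x,v)$ has negative second
variation on $\xi$, and its speed is bounded below by a fixed positive constant.

By proposition \ref{jacobi}, $(\tau,x,v/\epsilon)\in\Co_r$ for all
$(\tau,x,v)\in U$ and all small $\epsilon$. These points fill a volume proportional
to $\epsilon^{-n}$, and their speed is $O(1/\epsilon)$.
\qed

\begin{lemma}\label{frame}
If all the metrics $g_t$ are flat, there is a moving frame $\varphi_t$ such that
the coefficients of $\varphi_t^*g_t$ depend only on $t$.
\end{lemma}

{\sl Proof.} We use harmonic coordinates. The operator
$$\Lambda_t=\sum_{i,j}\partial_i\bigl(\sqrt{\det g_t}\;g_t^{ij}\,\partial_j\bigr)$$
is an isomorphism between the subspaces of functions of zero mean in the Sobolev
spaces $H^{l+2}(\T^n)$ and $H^l(\T^n)$, for every $l\geq0$, and it depends smoothly
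on $t$. The function $\Lambda_tx_i$ is periodic and has zero mean. So there is a
unique $h_i(t,\cdot)$ of zero mean such that $y_i=x_i+h_i(t,x)$ is harmonic for
$g_t$. The function $h_i$ is smooth, and by uniqueness it is periodic in $t$.

On a closed flat manifold harmonic $1$-forms are parallel, by Bochner's formula.
The forms $dy_i$ are therefore parallel. They are independent in cohomology, hence
independent at every point. It follows that $x\mapsto y$ is a covering map of
$\T^n$. It is homotopic to the identity, so it is a diffeomorphism. The scalar
products of the $dy_i$ are constant on $\T^n$, and we take for $\varphi_t$ the
inverse of this map.
\qed

\section{Means over the phase space}\label{means}

We now prove the two lemmas on integrals used in the proof of theorem \ref{main},
and then corollary \ref{graphs}. The first lemma is a form of Hopf's integral
inequality in which conjugate points are allowed and appear as an error term. The
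notation is that of section \ref{prelim}.

\begin{lemma}\label{mean}
Suppose that $g_t$ does not depend on $x$. There is a constant $C$, depending only
on the system, such that for every smooth $\xi:Z\to\R^n$ with compact support in
$\{|v|>r\}$,
$$\Q(\xi)\geq-C\int_{\Co_r}(1+\Vert W\Vert)\,|\xi|^2 .$$
\end{lemma}

{\sl Proof.} Let $F$ be the integrand of $\Q(\xi)$, and consider one complete
orbit. The times at which its speed exceeds $r$ form a disjoint union of open
intervals. The restriction of $\xi$ to the orbit vanishes outside finitely many of
them, and has compact support in each of these.

Let $I$ be one of these intervals. If the orbit has conjugate points in $I$, then
the whole piece of orbit over $I$ lies in $\Co_r$. If not, this piece is disjoint
from $\Co_r$, and $\int_IF\,dt\geq0$ by proposition \ref{jacobi}. So the integral
of $F$ over the part of any orbit which lies outside $\Co_r$ is non negative. Since
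the flow preserves $dx\,dp$, Fubini's theorem gives
$$\int_{Z\setminus\Co_r}F\geq0 .$$
On the other hand $G$ is uniformly positive and $B$ is bounded. Hence
$G\eta\cdot\eta+\xi\cdot B\eta\geq-C|\xi|^2$ for every vector $\eta$, and
$F\geq-C(1+\Vert W\Vert)|\xi|^2$ everywhere. We conclude by integrating this last
inequality over $\Co_r$.
\qed

The second lemma is the case of curves of a formula of Agmon and H\"ormander
\cite{AH}. Its proof is short, and we include it.

\begin{lemma}\label{arc}
Let $\Gamma:[0,1]\to\R^n$ be smooth, with $|\Gamma(t)-\Gamma(s)|\geq\delta|t-s|$
for some $\delta>0$. Let $h\in C_c^\infty(0,1)$ be complex valued, and
$m(p)=\int h(t)\exp(2\pi i\,\Gamma(t)\cdot p)\,dt$. Then for every
$\sigma\in C_c^\infty(\R^n)$,
$$\lim_{R\to\infty}\frac1{R^{n-1}}\int\sigma(p/R)\,|m(p)|^2\,dp
=\int_0^1\frac{|h(t)|^2}{|\dot\Gamma(t)|}
\Bigl(\int_{\dot\Gamma(t)^\perp}\sigma\Bigr)\,dt .$$
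\end{lemma}

{\sl Proof.} Let $\check\sigma(y)=\int\sigma(p)\exp(2\pi i\,y\cdot p)\,dp$.
Expanding the square, the expression under the limit becomes
$$R\iint h(t)\,\overline{h(s)}\,
\check\sigma\bigl(R(\Gamma(t)-\Gamma(s))\bigr)\,ds\,dt .$$
We substitute $s=t-\tau/R$. The new integrand is bounded by $C(1+|\tau|)^{-2}$,
because $\check\sigma$ decreases rapidly. By dominated convergence the limit is
$$\int_0^1|h(t)|^2\int_\R\check\sigma\bigl(\tau\dot\Gamma(t)\bigr)\,d\tau\,dt .$$
Finally, Fourier inversion in one variable gives
$\int_\R\check\sigma(\tau y)\,d\tau=|y|^{-1}\int_{y^\perp}\sigma$ for $y\neq0$.
\qed

{\bf Proof of corollary \ref{graphs}.}
\vspace{.3cm}

A C$^1$ function $u$ solves the Hamilton-Jacobi equation if and only if
$$\min_v\ \bigl(L(t,x,v)-\partial_tu-d_xu(v)\bigr)=0$$
at every point. In particular this property does not depend on the frame.

Let $u$ be a classical solution. The minimum is attained at
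$v=\partial_pH(t,x,d_xu)$, which is a bounded continuous vector field. By Peano's
theorem it has an integral curve $\gamma:\R\to\R^n$ through any given point
$(t,x)$. On each compact interval the action of $\gamma$ equals the increment of
$u$, and the action of any other curve with the same ends is at least this
increment. So $\gamma$ is an extremal which minimizes on every compact interval. By
proposition \ref{jacobi} it has no conjugate points.

The graph of $d_xu$ is therefore disjoint from the image of the open set $\Co_1$
under the Legendre transform. This transform changes volumes and large speeds by
bounded factors. If (\ref{growth}) holds, we get the second alternative.

Otherwise, by theorem \ref{main}, we may assume that the system is uniform. The
potentials are still periodic in the new frame. Since $B=0$, we can write
$A=b(t)+\nabla S_0$ with $b$ and $S_0$ periodic. Then
$E=-\dot b-\nabla(\partial_tS_0+V)$. As $E$ does not depend on $x$, the periodic
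function $\partial_tS_0+V$ depends only on $t$. Subtracting its primitive from
$S_0$, we find a function $S$ with periodic differential such that
$$L=\tfrac12\,G(t)v\cdot v+b(t)\cdot v+\partial_tS+\nabla S\cdot v .$$
For each $\eta\in\R^n$ the function
$$u_\eta=S+\eta\cdot x-\frac12\int_0^tK(\eta-b)\cdot(\eta-b)\,ds$$
is a classical solution. The graphs of $d_xu_\eta=\eta+\nabla S$ form a smooth
foliation of the whole phase space.
\qed

\section{A pendulum with free rotators.}\label{pendulum}

The following system shows that the exponent in theorem \ref{main} cannot be
improved. On $\T^n$, with $n\geq2$, let
$$L(x,v)=\tfrac12|v|^2-\cos2\pi x_1 .$$
The coordinates $x_2,\ldots,x_n$ move freely and the Jacobi equation splits. So an
extremal has conjugate points exactly when its first coordinate, which is a motion
of the pendulum, has them.

Let $h=\frac12v_1^2+\cos2\pi x_1$ be the energy of the pendulum. The velocity
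$\dot x_1$ solves its Jacobi equation. If $h>1$ this solution never vanishes, and
by Sturm's separation theorem there are no conjugate points. If $-1<h<1$ it
vanishes infinitely often, and there are conjugate points. The levels $h=\pm1$ have
measure zero. The region $h<1$ lies in $|v_1|\leq2$, and its area is
$$\int_0^1 2\sqrt{2-2\cos2\pi x_1}\;dx_1=\frac8\pi .$$
An orbit with $|(v_2,\ldots,v_n)|>r$ has speed greater than $r$ at all times. If
$\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$, we conclude that for
every $r$,
$$\lim_{R\to\infty}\frac{N_r(R)}{R^{n-1}}=\frac8\pi\,\omega_{n-1} .$$

\section{Other examples.}

We end with four examples which show the role of the hypotheses.

The dimension must be at least two. The pendulum alone has conjugate points, so it
is not uniform in any frame. But $\Co_r$ is empty for $r\geq2$.

The Hamiltonian must be quadratic in the momenta; convexity is not enough. Let
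$\theta$ be a smooth function with compact support, equal to $1$ near the origin,
and
$$H(x,p)=\tfrac12|p|^2+\epsilon\,\theta(p)\cos2\pi x_1 .$$
For small $\epsilon>0$ this is a Tonelli Hamiltonian. The equilibria with
$x_1=\frac12$ and $p=0$ have conjugate points, while all fast orbits are those of a
free particle.

The forces must come from a Lagrangian. For the equations
$$\ddot x_1=\sin2\pi x_2,\qquad\ddot x_2=0$$
on $\T^2$, a Jacobi field which vanishes twice has $\xi_2=0$, and then $\xi_1=0$.
So there are no conjugate points. The orbits with $x_2\equiv0$ have bounded speed,
and those with $x_2\equiv\frac14$ do not. In a uniform system the momenta of two
orbits differ by a constant, so this system is not uniform in any frame.

Lastly, the torus cannot be replaced by an arbitrary closed manifold. Let $(M,g)$
have negative curvature, and let $V:M\to\R$ have a non degenerate minimum. The
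corresponding equilibrium of $L=\frac12g(v,v)-V$ has conjugate points. For large
$h$, however, the Jacobi metric $2(h-V)g$ has negative curvature, so its geodesics
are minimizing in the universal cover. The action of $L+h$ along any curve is at
least its length in this metric, with equality on the orbits of energy $h$. These
orbits therefore minimize the action, and none of them has conjugate points.

\end{document}
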